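\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\dett}{\det\nolimits_2}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\mch}{\mathcal H}
\newcommand{\mcb}{\mathcal B}
\newcommand{\mcc}{\mathcal C}
\newcommand{\mcx}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fE}{\mathfrak E}
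\newcommand{\sK}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\ul}{\mathrm{ul}}

\begin{document}

\title{Edge states without topological protection:\\ a converse to the bulk--edge correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonzero edge index $\nu$ forces edge states to fill a bulk gap. The helical-like edge states of super honeycomb structures, like valley Hall states, have $\nu=0$, and the bulk--edge correspondence says nothing about their stability. In this paper we prove a sharp converse to the correspondence. We consider a second-order elliptic operator in the plane which is gapped on both sides of a Lipschitz edge, and any energy $E$ in the gap. We show that a real potential, arbitrarily small in $C^k$ and supported in arbitrarily small discs along the edge, leaves exactly $|\nu|$ bounded edge states at every energy near $E$, all travelling in the same direction. If $\nu=0$, it opens a spectral gap around $E$. No periodicity is assumed, so the edge may be irrational, curved or disordered. It follows that the edge spectrum either fills the bulk gap for every potential on the discs, or is nowhere dense for a generic one. Every scalar time-reversal symmetric edge is of the second kind. The potential is obtained by maximizing a regularized determinant.
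\end{abstract}

\section{Introduction and notations}

\subsection{Introduction}

Waves guided along the edge between two insulating media are valued because they can survive imperfections. When time-reversal symmetry is broken, a theorem explains why. The edge carries an integer $\nu$, which the bulk--edge correspondence identifies with the difference of the two Chern numbers \cite{KRS,PS,Drouot21}. If $\nu\neq0$, the edge spectrum fills the bulk gap, even along curved edges, and no modification near the edge can change this \cite{LT,DZ}. The correspondence gives no information when $\nu=0$, nor about edge states in excess of $|\nu|$. In this paper we show that all such states can be removed, at any prescribed energy, by an arbitrarily small potential.

The case $\nu=0$ includes two widely used designs based on the honeycomb lattice. Valley Hall states bifurcate from Dirac points under parity breaking \cite{FW,FLW}. Helical-like states bifurcate from the double Dirac cone of a super honeycomb structure, as proposed by Wu and Hu \cite{WH}. Cao and Zhu \cite{CZ} constructed the latter for a domain wall along a rational edge, and related them to local topological charges and to the parities of bulk modes. Ammari and Qiu proved that such modes persist under a class of reflection symmetric perturbations in a discrete model \cite{AQ1}, and they studied valley Hall modes at sharp bends \cite{AQ2}. Irrational edges are analyzed in \cite{AW}. Li, Lin and Zhang \cite{LLZ} derive stability from a nonzero spectral flow, and point out that zero spectral flow does not exclude persistent edge states. On the other side, physical arguments and experiments indicate that reciprocal edges are not immune to backscattering \cite{XWA,Rosiek,Hu}. This leaves a basic question: can an edge be protected against small perturbations by anything other than $\nu$?

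The known ways of opening gaps do not answer it. Classifications by $K$-theory \cite{PS} allow large deformations and auxiliary bands. Perturbation theory, as in the Peierls instability \cite{KL} or in \cite{BE}, needs Bloch waves and a nonvanishing matrix element. Without periodicity, Avila, Bochi and Damanik \cite{ABD} open gaps by $C^0$-small perturbations for a class of one-dimensional operators, using $2\times2$ transfer matrices. A general edge in the plane has neither Bloch waves nor finite transfer matrices, and it may carry many channels together with localized states.

We consider the operator
$$\mch=D\cdot a(x)D+b(x)\cdot D+D\cdot b(x)+V(x),\qquad D=-i\nabla,$$
and assume only that an energy $E$ lies in a gap away from a Lipschitz graph; see Section \ref{sec:operators}. Along the graph we place one small disc per unit length. Our main result, Theorem \ref{thm:main}, provides a real potential $v$ on these discs, as small as we wish in $C^k$, with the following properties.
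\begin{itemize}
\item At every energy near $E$, the operator $\mch+v$ has exactly $|\nu|$ linearly independent bounded edge states, and all of them travel in the direction given by the sign of $\nu$.
\item If $\nu=0$, then $\mch+v$ has a spectral gap around $E$.
\end{itemize}
The width of the energy window is uniform over all operators with given bounds. Thus $\nu$ is the only obstruction to opening a gap. When $b=0$ it always vanishes, so no local topological charge or band inversion can protect a scalar time-reversal symmetric edge against general small potentials. To our knowledge, this is the first converse to the bulk--edge correspondence that opens a gap by small scalar potentials for aperiodic edges.

The potential is chosen variationally, in the spirit of the Peierls instability, but with the determinant of $\mch+v-E$ in place of the ground state energy. Maximizing the determinant pushes all resonances away and makes the Green's function bounded. We then test maximality with many weak perturbations placed very far apart. This leads to an inequality for an explicit function of finite matrices, which fails as soon as two states travel in opposite directions. Several ideas are borrowed. We use limit operators as in \cite{RRS}, and Ramsey's theorem as in the construction of spreading models \cite{BS}. The complex shift in Lemma \ref{lem:matrix} is related to Herman's subharmonicity method and the Herman--Avila--Bochi formula \cite{Herman,AB}. Our formula for $\nu$ is Kitaev's flow of a unitary matrix \cite[Appendix C]{Kitaev}.

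The rest of the paper proceeds as follows. Section \ref{sec:operators} introduces edge operators, currents and the index. Section \ref{sec:extremal} constructs the potential. Section \ref{sec:effective} derives the effective finite-dimensional model and excludes counter-propagating states. Section \ref{sec:main} states and proves the main theorem. Section \ref{sec:topological} gives its topological consequences, and Section \ref{sec:example} applies them to super honeycomb structures. Appendix \ref{app} identifies $\nu$ with the usual edge index.

\subsection{Notations}
\begin{itemize}
\item The edge is the graph $x_2=h(x_1)$ of a Lipschitz function with $h(0)=0$, and $d(x)=|x_2-h(x_1)|$.
\item The discs: fix $0<r\le1/4$. For $j\in\Z$ put $p_j=(j,h(j))$ and $B_j=B(p_j,r)$. The indicator function of the smaller disc $B(p_j,r/2)$ is $\Pi_j$, and
$$\Pi_+=\sum_{j\ge0}\Pi_j,\qquad \Pi_-=\sum_{j<0}\Pi_j,\qquad \Pi=\Pi_++\Pi_-.$$
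\item The switch functions: $\theta_j(x)=\theta(x_1-j)$, where $\theta$ is smooth and nondecreasing, $\theta(s)=0$ for $s\le-3/4$, and $\theta(s)=1$ for $s\ge-1/4$. Thus $\theta_j=1$ on $B_l$ for $l\geq j$, and $\theta_j=0$ on $B_l$ for $l<j$.
\item $\|\cdot\|$ is the $L^2(\R^2)$ norm or the operator norm, and $\langle\cdot,\cdot\rangle$ is antilinear in the first slot. With $\chi_x$ the indicator function of $B(x,1)$,
$$\|f\|_{\ul}=\sup_x\|\chi_xf\|,\qquad \|f\|_*=\sup_j\|f\|_{L^2(B_j)}.$$
\item $\|\cdot\|_2$ is the Hilbert--Schmidt norm and $\dett(1+T)=\det((1+T)e^{-T})$. We recall from \cite[Chapter 9]{Simon} that $\dett(1+T)$ is analytic in $T$, is Lipschitz on $\|\cdot\|_2$-bounded sets, and vanishes exactly when $1+T$ is not invertible. Moreover
\begin{equation}\label{eq:detmult}
\dett\big((1+T)(1+T')\big)=\dett(1+T)\dett(1+T')\,e^{-\tr TT'}.
\end{equation}
\item $C$ and $c$ are positive constants which may change from line to line. Unless a particular object has been fixed, they depend only on the parameters $M,r,k,\varepsilon$ introduced in the text.
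\end{itemize}

\section{Bulk and edge operators}\label{sec:operators}

This section describes the class of operators, shows that it is compact, and defines the current of an edge state and the index of an edge.

\subsection{Edge operators and the bulk gap}

An operator is \emph{of type $M$} if it has the form
\begin{equation}\label{eq:form}
A=D\cdot aD+b\cdot D+D\cdot b+V,
\end{equation}
where $a,b,V$ are real, $a=a^{\mathrm T}\ge1/M$, and $\|a\|_{W^{1,\infty}},\|b\|_{W^{1,\infty}},\|V\|_\infty\le M$. It is self-adjoint on $H^2(\R^2)$. We say that $A_n\to A$ if $a_n,b_n$ converge locally uniformly and $V_n$ converges weakly-$*$. The operators of type $M$ form a compact metrizable space. We use three standard facts.
\begin{enumerate}
\item Interior estimates: the $H^2$ norm of $f$ on a disc is bounded by the $L^2$ norms of $f$ and $Af$ on a larger disc. Solutions of $Af=0$ obey the corresponding $C^1$ bounds.
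\item Unique continuation: a solution of $Af=0$ on a connected open set which vanishes on a nonempty open subset is zero \cite[Theorem 17.2.6]{Hormander}.
\item The embedding of $H^2$ into $L^2$ on a disc is Hilbert--Schmidt. Hence operators $T$ supported in a fixed disc, with $T$ and $T^*$ uniformly bounded from $L^2$ to $H^2$, form a precompact set for $\|\cdot\|_2$.
\end{enumerate}

\begin{definition}[\textbf{Bulk gap}]\label{def:gap}
Let $M\ge1$. The energy $E\in\R$ lies in the \emph{bulk gap of $\mch$ with constant $M$} if $|h'|\le M$, the operator $\mch-E$ is of type $M$, and
\begin{equation}\label{eq:gap}
\|(\mch-E)f\|\ge\|f\|/M\quad\text{for all $f\in H^2(\R^2)$ vanishing on }\{d\le M\}.
\end{equation}
The bulk gap of $\mch$ is the open set of energies for which this holds with some $M$.
\end{definition}

\begin{remark}\label{rem:bulk}
Suppose that the coefficients of $\mch$ approach those of two bulk operators $\mch_\pm$, in the norms above, as $\pm(x_2-h(x_1))\to\infty$. Then every $E\notin\sigma(\mch_+)\cup\sigma(\mch_-)$ lies in the bulk gap. Indeed, $f$ in \eqref{eq:gap} splits into two parts with disjoint supports, one on each side. Inside the strip $\{d\le M\}$ the coefficients are arbitrary.
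\end{remark}

The next lemma says that absorption in small discs is enough to make the operator invertible.

\begin{lemma}[\textbf{Absorption in small discs}]\label{lem:abs}
Let the points of $Z\subset\R^2$ have mutual distances at least $1$, and let $\Pi_Z$ be the indicator function of $\bigcup_{p\in Z}B(p,r/2)$. Let $A$ be of type $M'$, and suppose that $\|Af\|\ge\|f\|/M'$ whenever $f\in H^2$ vanishes within distance $M'$ of $Z$. Then, with $M_1=M_1(M',r)$,
\begin{equation}\label{eq:obs}
\|f\|\le M_1\big(\|Af\|+\|\Pi_Zf\|\big),\qquad f\in H^2.
\end{equation}
Whenever \eqref{eq:obs} holds, $A\pm iP$ is invertible for every bounded operator $P\ge c\Pi_Z$, and $R=(A-i\Pi_Z)^{-1}$ satisfies
\begin{equation}\label{eq:CT}
\|\chi_xR\chi_y\|_2\le Ce^{-c|x-y|}.
\end{equation}
\end{lemma}

\begin{proof}
Apply the hypothesis to $f$ times a cutoff which vanishes within distance $M'$ of $Z$ and equals $1$ beyond distance $M'+1$. With $\varrho=M'+2$, interior estimates give
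$$\|f\|^2\le C\|Af\|^2+C\sum_{p\in Z}\|f\|^2_{L^2(B(p,\varrho))}.$$
For every $\alpha>0$ there is $C_\alpha$ such that
$$\|f\|_{L^2(B(p,\varrho))}\le\alpha\|f\|_{L^2(B(p,\varrho+1))}+C_\alpha\big(\|Af\|_{L^2(B(p,\varrho+1))}+\|f\|_{L^2(B(p,r/2))}\big).$$
Otherwise a normalized sequence of counterexamples would converge to a nonzero solution of an equation of type $M'$ vanishing on a disc. Square, sum over $p$ and take $\alpha$ small to obtain \eqref{eq:obs}.

Taking imaginary parts gives $\|P^{1/2}f\|^2\le\|f\|\,\|(A\pm iP)f\|$. Inserting this in \eqref{eq:obs} gives $\|f\|\le C\|(A\pm iP)f\|$ for both signs, hence invertibility. Conjugation by a slowly varying exponential weight is a small perturbation from $H^2$ to $L^2$. This is the Combes--Thomas argument \cite{CT}, and with facts 1 and 3 it gives \eqref{eq:CT}.
\end{proof}

Let $E$ lie in the bulk gap of $\mch$ with constant $M$. Take $Z=\{p_j\}$, so that $\Pi_Z=\Pi$. By the lemma there is $M_1=M_1(M,r)\ge M$ such that the operators
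\begin{equation}\label{eq:family}
\mch+v+w-E,\qquad \|v\|_\infty\le1,\quad v=0\text{ outside }\textstyle\bigcup_jB_j,\quad \|w\|_\infty\le1/(2M),
\end{equation}
with $v,w$ real, are of type $M_1$ and satisfy \eqref{eq:obs}.

\begin{definition}[\textbf{The class $\fA$ and hulls}]
$\fA$ is the set of pairs $(A,h)$ such that $A$ is of type $M_1$, $|h'|\le M$, $h(0)=0$, and \eqref{eq:obs} holds with $Z=\{p_j\}$. We let $h$ converge locally uniformly, and we omit $h$ from the notation. The translation $\tau_j$ moves $p_j$ to the origin: $(\tau_jf)(x)=f(x+p_j)$. It acts on $\fA$, and the \emph{hull} of $A$ is the closure of $\{\tau_jA:j\in\Z\}$.
\end{definition}

\begin{lemma}[\textbf{Compactness}]\label{lem:compact}
$\fA$ is compact, and $A\mapsto\chi_xR\chi_y$ is continuous on $\fA$ in the norm $\|\cdot\|_2$.
\end{lemma}

\begin{proof}
Let $A_n\to A$ with $A_n\in\fA$, and take $\mu$ with $A_n+\mu\ge1$. The resolvents $(A_n+\mu)^{-1}$ obey \eqref{eq:CT}. By fact 3 they have local limits in $\|\cdot\|_2$. Any limit is a bounded right inverse of $A+\mu$, so the resolvents converge strongly to $(A+\mu)^{-1}$. For $f\in H^2$ put $f_n=(A_n+\mu)^{-1}(A+\mu)f$. Then $f_n\to f$ and $A_nf_n\to Af$, so \eqref{eq:obs} passes to the limit. The same argument gives the convergence of $R$.
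\end{proof}

\subsection{Edge states and their currents}

Let $A\in\fA$ and $\phi\in H^2_{\rm loc}$, with $\|\phi\|_{\ul}$ and $\|A\phi\|_{\ul}$ finite. Cutting off $\phi$ on large discs and using \eqref{eq:CT}, we find
\begin{equation}\label{eq:rep}
\phi=R(A\phi-i\Pi\phi),\qquad\text{so}\qquad\|\phi\|_{\ul}\le C\big(\|A\phi\|_{\ul}+\|\phi\|_*\big).
\end{equation}
If $A\phi$ is supported in the discs $B_j$, then also
\begin{equation}\label{eq:decay}
\|\phi\|_{H^2(B(x,1))}\le Ce^{-c\,d(x)}\big(\|A\phi\|_*+\|\phi\|_*\big).
\end{equation}
Let $\mcb(A)$ be the space of bounded solutions of $A\psi=0$, with norm $\|\cdot\|_*$. By \eqref{eq:decay} its elements decay exponentially away from the edge. We call them \emph{edge states}.

The current through the $j$-th cross-section is the Hermitian form
$$J_j(\phi,\psi)=\langle\phi,i[A,\theta_j]\psi\rangle=\int\theta'(x_1-j)\Big(\bar\phi\,(aD\psi)_1+\overline{(aD\phi)_1}\,\psi+2b_1\bar\phi\psi\Big)dx.$$
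We write $J_j(\phi)=J_j(\phi,\phi)$. For $j<l$, and functions decaying exponentially as $|x_2|\to\infty$,
\begin{equation}\label{eq:cons}
J_j(\phi,\psi)-J_l(\phi,\psi)=i\langle A\phi,(\theta_j-\theta_l)\psi\rangle-i\langle(\theta_j-\theta_l)\phi,A\psi\rangle.
\end{equation}
So on $\mcb(A)$ the form $J=J_j$ is independent of $j$. Edge states with $J(\psi)>0$ travel to the right. For $\phi\in H^2$ we have
\begin{equation}\label{eq:consL2}
J_j(\phi)=2\im\langle\theta_j\phi,A\phi\rangle=-2\im\langle(1-\theta_j)\phi,A\phi\rangle.
\end{equation}

We will often pass to limits in the following way. Let $A_n\in\fA$, and let $\phi_n$ satisfy \eqref{eq:decay} with a bounded right-hand side. Along a subsequence, $A_n\to A$ and $\phi_n\to\phi$ in $H^1_{\rm loc}$, and all currents converge by \eqref{eq:decay}. If $A_n\phi_n\to0$ locally, then $\phi\in\mcb(A)$.

\subsection{The edge index}

For $\beta>0$ we add loss on the right and gain on the left:
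$$L_\beta=A-i\beta(\Pi_+-\Pi_-):\ H^2\to L^2.$$

\begin{proposition}[\textbf{Edge index}]\label{prop:index}
For $A\in\fA$, the operator $L_\beta$ is Fredholm. Its index $\nu(A)$ is independent of $\beta$, and
\begin{equation}\label{eq:nu}
\nu(A)=4\|\Pi_+R\Pi_-\|_2^2-4\|\Pi_-R\Pi_+\|_2^2.
\end{equation}
The index is translation invariant and locally constant on $\fA$. It vanishes if $A$ is invertible, and it vanishes if $b=0$.
\end{proposition}

\begin{proof}
Let $R_\beta=(A-i\beta\Pi)^{-1}$ and $S=1+2i\beta\Pi R_\beta\Pi$. The resolvent identity shows that $S$ is unitary on the range of $\Pi$. The operator $L_\beta R_\beta=1+2i\beta\Pi_-R_\beta$ is block triangular, with diagonal blocks $T=\Pi_-S\Pi_-$ and the identity. On the range of $\Pi_-$,
$$1-T^*T=(\Pi_+S\Pi_-)^*(\Pi_+S\Pi_-),\qquad 1-TT^*=(\Pi_-S\Pi_+)(\Pi_-S\Pi_+)^*.$$
Both are trace class by \eqref{eq:CT}. Hence $T$ and $L_\beta$ are Fredholm, with index $\tr(1-T^*T)-\tr(1-TT^*)$. The index is constant in $\beta$, and $\beta=1$ gives \eqref{eq:nu}.

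By \eqref{eq:CT} and Lemma \ref{lem:compact}, the right-hand side of \eqref{eq:nu} is continuous on $\fA$. Moving one disc from $\Pi_+$ to $\Pi_-$ is a compact perturbation of $L_\beta$, which gives translation invariance. If $A$ is invertible, so is $L_\beta$ for small $\beta$. If $b=0$, then $\overline R=R^*$, and the two terms in \eqref{eq:nu} are equal.
\end{proof}

We call $\nu=\nu(\mch-E)$ the \emph{edge index} of $\mch$ at $E$. It is shared by all operators \eqref{eq:family} and by their hulls. It is constant on each interval of the bulk gap.

\section{Extremal potentials}\label{sec:extremal}

This section constructs the potential $v$. We maximize a determinant in a large disc, prove bounds independent of the disc, and pass to the limit. Throughout, $A=\mch-E$ is as in Definition \ref{def:gap}.

\subsection{The variational problem}

Fix $k\in\N$ and $0<\varepsilon\le1$. Let $\mcx$ be the real Sobolev space $H_0^{k+2}(B(0,r))$. We multiply its usual Hilbert norm by a constant, so that the new norm $|\cdot|$ satisfies $\|t\|_{C^k}\le\varepsilon|t|$. The embedding of $\mcx$ into $C^k$ is compact. Fix $u\in\mcx$ with $|u|=1$, $u\ge0$, and $u\ge c$ on $B(0,r/2)$. On the open unit ball of $\mcx$ define the barrier
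$$\rho(t)=(1-|t|^2)^{-1}.$$

Choose $\mu=\mu(M)$ with $A+\mu\ge1$, and put $G_0=(A+\mu)^{-1}$. This operator obeys \eqref{eq:CT}. For large $N$ let
$$A_N=A+\mu\one_{\{|x|>N\}}.$$
Let $Z$ consist of the points $p_j$ with $|p_j|\le N-1$, together with a maximal $1$-separated subset of the circle $|x|=N$. We identify $(v_p)_{p\in Z}\in\mcx^Z$ with the potential $v=\sum_pv_p(\cdot-p)$.

If all $|v_p|\le1$, then Lemma \ref{lem:abs} applies to $A_N+v$ and $Z$, with constants independent of $N$. Indeed, a function vanishing within a large fixed distance of $Z$ splits into two parts. The part inside the circle vanishes on $\{d\le M\}$ and obeys \eqref{eq:gap}. On the part outside the circle the operator is $A+\mu\geq1$.

Define
$$\mathcal D(v)=\dett\big(1+G_0(v-\mu\one_{\{|x|\le N\}})\big).$$
It is nonzero exactly when $A_N+v$ is invertible. The entire function $s\mapsto\mathcal D(s\sum_pu(\cdot-p))$ is nonzero at $s=-i$ by Lemma \ref{lem:abs}, so it is nonzero at some $s\in(-1,1)$. Also $\mathcal D$ is weakly continuous on bounded subsets of $\mcx^Z$, and $\rho$ is weakly lower semicontinuous. Therefore
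\begin{equation}\label{eq:functional}
\log|\mathcal D(v)|-\sum_{p\in Z}\rho(v_p)
\end{equation}
attains a finite maximum over $\{|v_p|<1\text{ for all }p\}$. Fix a maximizer $v$, and let $G=(A_N+v)^{-1}$. This operator is self-adjoint, and
\begin{equation}\label{eq:res}
G=G_0+G_0WG,\qquad W=\mu\one_{\{|x|\le N\}}-v.
\end{equation}
For $t=\sum_pt_p(\cdot-p)$, possibly complex, \eqref{eq:detmult} and \eqref{eq:res} give
\begin{equation}\label{eq:q}
q(t):=\frac{\mathcal D(v+t)}{\mathcal D(v)}=\dett(1+Gt)\,e^{\tr((G-G_0)t)}.
\end{equation}
For real $t$ with all $|v_p+t_p|<1$, maximality says that
\begin{equation}\label{eq:max}
\log|q(t)|\le\sum_p\big(\rho(v_p+t_p)-\rho(v_p)\big).
\end{equation}

\subsection{Uniform bounds}

\begin{proposition}[\textbf{Bounds at the maximizer}]\label{prop:bounds}
There is $C_0=C_0(M,r,k,\varepsilon)$, independent of $N$, such that
\begin{equation}\label{eq:E1}
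\|\chi_xG\chi_y\|\le C_0\qquad\text{for all }x,y\in\R^2,
\end{equation}
and, for real $t=\sum_pt_p(\cdot-p)$ with all $|t_p|\le1/C_0$,
\begin{equation}\label{eq:E2}
\log|\dett(1+Gt)|\le C_0\sum_p|t_p|^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Pi_p$ be the indicator function of $B(p,r/2)$, and put
$$m=1+\max_{p,p'\in Z}\|\Pi_pG\Pi_{p'}\|.$$
With $R=(A_N+v-i\Pi_Z)^{-1}$ we have $G=R-iR\Pi_ZR^*+R\Pi_ZG\Pi_ZR^*$. So \eqref{eq:CT} gives $\|\chi_xG\chi_y\|\le Cm$ for all $x,y$. We will show that $m\le Cm^{1/2}$.

\emph{Step 1: growth of $q$ at complex arguments.} Fix $p,p'\in Z$, and let $\chi$ be the indicator function of $B(p,r)\cup B(p',r)$. Iterating \eqref{eq:res} gives
$$\chi G\chi=\chi G_0\chi+T_1+T_2,\qquad T_1=\sum_{n=1}^{11}\chi(G_0W)^nG_0\chi,\qquad T_2=\chi(G_0W)^{12}G\chi.$$
Since $\|\chi G_0\|_2\le C$, the trace norm of $T_1$ is at most $C$. Let $\omega(x)=(1+\dist(x,\{p,p'\}))^{-2}$. Then $\|\omega G\chi\|\le Cm$, and $\|\omega^{n+1}G_0W\omega^{-n}\|_2\le C$ for $1\le n\le12$ by \eqref{eq:CT}. Write
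$$T_2=(\chi\omega^{-13})(\omega^{13}G_0W\omega^{-12})\cdots(\omega^2G_0W\omega^{-1})(\omega G\chi).$$
There are twelve Hilbert--Schmidt factors. By H\"older's inequality for Schatten classes, the singular values of $T_2$ satisfy $\sum_ns_n(T_2)^{1/6}\le Cm^{1/6}$.

Let $t=\chi t$ be complex with $\|t\|_\infty\le s_0$. Here $s_0\in(0,1/2]$ is a constant so small that $T_0=(\chi G_0\chi+T_1)t$ has norm at most $1/2$. Then
$$q(t)=\dett(1+T_0)\,e^{\tr T_1t}\det\big(1+(1+T_0)^{-1}T_2t\big).$$
We use $|\det(1+T)|\le\prod_n(1+s_n(T))$ and $\log(1+s)\le6s^{1/6}$ to obtain
\begin{equation}\label{eq:growth}
\log|q(t)|\le\ell:=Cm^{1/6}.
\end{equation}
We may assume that $\ell\ge2$.

\emph{Step 2: distance from the boundary of the ball.} Let $f(s)=q(-sv_p(\cdot-p))$. Then $f(0)=1$, and $\log|f|\le\ell$ for $|s|\le s_0$. On the segment $[s_0/4,s_0/2]$, \eqref{eq:max} gives $\log|f|\le C-\rho(v_p)$. Apply the two-constants theorem in the disc $|s|<s_0$ slit along this segment. It yields $0\le\alpha(C-\rho(v_p))+(1-\alpha)\ell$, with an absolute constant $\alpha\in(0,1)$. Hence
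\begin{equation}\label{eq:interior}
\rho(v_p)\le C\ell,\qquad 1-|v_p|\ge c/\ell.
\end{equation}

\emph{Step 3: absence of resonances.} Let $U=\sum_{p''\in\{p,p'\}}u(\cdot-p'')$ and $f(s)=q(sU)$. Put $s_1=c\ell^{-2}$ with $c$ small. By \eqref{eq:interior}, the gradient of $\rho$ is at most $C\ell^2$ within distance $s_1$ of $v_p$ and of $v_{p'}$. So \eqref{eq:max} gives $\log|f|\le C$ on $[-s_1,s_1]$. By \eqref{eq:growth}, $\log|f|\le\ell$ on $|s|\le s_1$.

In either half of the disc $|s|<s_1$, the harmonic measure of the semicircle at $s$ is at most $C|s|/s_1$. Therefore $|f|\le C$ for $|s|\le s_1/\ell$. Since $f(0)=1$, the Schwarz lemma shows that $f$ has no zero in $|s|<cs_1/\ell$. By \eqref{eq:q}, $f(-1/\lambda)=0$ for every nonzero eigenvalue $\lambda$ of the compact self-adjoint operator $U^{1/2}GU^{1/2}$. So this operator has norm at most $C\ell^3$. As $U\ge c(\Pi_p+\Pi_{p'})$ and $p,p'$ are arbitrary,
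$$m\le C\ell^3\le Cm^{1/2}.$$
Thus $m\le C$ and $\ell\le C$, which proves \eqref{eq:E1}.

\emph{Step 4: the determinant inequality.} By \eqref{eq:interior}, the Hessian of $\rho$ is bounded on a ball of fixed radius around each $v_p$. Since $\dett(1+Gt)=1+O(\|t\|_\infty^2)$, the first-order condition at the maximizer reads
$$\re\tr((G-G_0)t)=\sum_p\rho'(v_p)t_p.$$
Subtracting this from \eqref{eq:max} gives \eqref{eq:E2}.
\end{proof}

\subsection{Extremal operators}

\begin{definition}[\textbf{Extremal operators}]
An operator $A\in\fA$ is \emph{extremal} if there is a linear map $G:L^2_{\rm comp}\to H^2_{\rm loc}$ with $AG=1$ and $\langle f,Gg\rangle=\langle Gf,g\rangle$ which satisfies \eqref{eq:E1} and \eqref{eq:E2}. In \eqref{eq:E2}, $t=\sum_jt_j(\cdot-p_j)$ is now any finite sum, and the determinant is taken on $L^2$ of the discs involved. The set of extremal operators is denoted by $\fE$.
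\end{definition}

\begin{proposition}[\textbf{Existence}]\label{prop:exist}
The set $\fE$ is compact and translation invariant. For $\mch$ and $E$ as in Definition \ref{def:gap}, there is a real $v$, vanishing outside $\bigcup_jB_j$, such that $\|v\|_{C^k}\le\varepsilon$ and $\mch+v-E\in\fE$.
\end{proposition}

\begin{proof}
By \eqref{eq:E1}, symmetry and facts 1 and 3, any sequence of such maps $G$ has a subsequence converging locally in $\|\cdot\|_2$. The equation $AG=1$, the symmetry and both inequalities pass to the limit. So $\fE$ is closed. Translation invariance is clear.

Now take the maximizers as $N\to\infty$. Along a subsequence each $v_{p_j}$ converges weakly in $\mcx$, and $G$ converges locally in $\|\cdot\|_2$. The circle $|x|=N$ and its discs leave every compact set. The limit potential has the stated properties.
\end{proof}

\section{The effective model along the edge}\label{sec:effective}

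The aim of this section is the following theorem. It says that an extremal edge cannot support two states travelling in opposite directions, since a combination of them would have zero current.

\begin{theorem}[\textbf{Absence of standing edge states}]\label{thm:nostanding}
If $A\in\fE$ and $0\ne\psi\in\mcb(A)$, then $J(\psi)\ne0$.
\end{theorem}

We fix $A\in\fE$, its Green's operator $G$, and $0\neq\psi\in\mcb(A)$. We first extract a finite-dimensional space of edge states from the long-range part of $G$. Then we transfer \eqref{eq:E2} to this space.

\subsection{The long-range part of the Green's function}

By \eqref{eq:rep}, $G=R-iR\Pi G$. Hence $\|\chi_xG\chi_y\|\le Ce^{-c|x-y|}+Ce^{-c\,d(x)}$, and by symmetry the same holds with $d(y)$. For $|x-y|\ge3$, interior estimates show that $G$ has a kernel $G(x,y)=\overline{G(y,x)}$ which solves the equation in $x$, and
\begin{equation}\label{eq:kernel}
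|G|+|\nabla_xG|+|\nabla_yG|\le Ce^{-c|x-y|}+Ce^{-c(d(x)+d(y))}.
\end{equation}
Let $\phi$ solve $A\phi=0$ on the slab $j-1<x_1<l$ and decay exponentially as $|x_2|\to\infty$. Applying \eqref{eq:cons} to the pair $(Gf,\phi)$ gives Green's formula
\begin{equation}\label{eq:green}
\phi(x)=iJ_l\big(G(\cdot,x),\phi\big)-iJ_j\big(G(\cdot,x),\phi\big),\qquad j+4\le x_1\le l-4.
\end{equation}

If $\tau_j\psi\to0$ locally as $|j|\to\infty$, then \eqref{eq:green} would give $\psi=0$. So this fails at one end of the edge. The class $\fE$ is invariant under $x\mapsto-x$, and we may assume that it fails at $+\infty$. Choose integers $j_n$ with $j_{n+1}-j_n\to+\infty$ such that
$$\tau_{j_n}A\to A_\infty,\qquad\tau_{j_n}\psi\to\psi_\infty\ne0.$$
Then $\psi_\infty\in\mcb(A_\infty)$ and $J(\psi_\infty)=J(\psi)$. Write $z_n=p_{j_n}$.

By \eqref{eq:kernel}, the functions $G(\cdot+z_n,\cdot+z_{n'})$ with $n<n'$ are bounded and equicontinuous on each compact set once $n$ is large. Color each pair $n<n'$ by a ball of a finite cover of this precompact family. Ramsey's theorem gives an infinite set of indices whose pairs all have the same color. Repeating this with finer covers and larger compact sets, and diagonalizing, we obtain a subsequence such that
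\begin{equation}\label{eq:ramsey}
G(x+z_n,y+z_{n'})\to\sK(x,y)\qquad\text{as }n\to\infty,\text{ uniformly in }n'>n,
\end{equation}
locally uniformly in $x,y$. For the opposite order of the two points, the limit is $\sK^*(x,y)=\overline{\sK(y,x)}$. The functions $\sK(\cdot,y)$ and $\sK^*(\cdot,y)$ belong to $\mcb(A_\infty)$, and $|\sK(x,y)|\le Ce^{-c(d(x)+d(y))}$. Here $d$ refers to the limit edge.

\begin{lemma}[\textbf{Finite rank}]\label{lem:rank}
There is a finite-dimensional space $\mcc\subset\mcb(A_\infty)$ containing $\psi_\infty$, with a basis $e_1,\dots,e_m$, such that
$$\sK(x,y)=\sum_{\alpha,\beta}K_{\alpha\beta}\,e_\alpha(x)\overline{e_\beta(y)},\qquad\int u\,\overline{e_\alpha}e_\beta=\delta_{\alpha\beta},\qquad J(e_\alpha,e_\beta)=\frac{\delta_{\alpha\beta}}{\lambda_\alpha}.$$
Here the $\lambda_\alpha$ are real and nonzero, and $i(K-K^*)=\diag(\lambda_1,\dots,\lambda_m)$.
\end{lemma}

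\begin{proof}
On $\mcb(A_\infty)$ define
$$(Q\phi)(x)=iJ\big(\sK^*(\cdot,x)-\sK(\cdot,x),\phi\big).$$
A bounded sequence in $\mcb(A_\infty)$ has a subsequence converging in $H^1_{\rm loc}$, with the uniform decay \eqref{eq:decay}. By the bound on $\sK$, its image under $Q$ converges in norm. So $Q$ is compact, and $\mcc=\ker(1-Q)$ has finite dimension.

Apply \eqref{eq:green} at the point $x+z_n$, with $j=j_{n-1}$ and $l=j_{n+1}$, to each of the three functions
$$\psi,\qquad G(\cdot,y+z_{n+2}),\qquad G(\cdot,y+z_{n-2}).$$
For each function, the translates by $z_{n-1}$, $z_n$ and $z_{n+1}$ have a common limit. These limits are $\psi_\infty$, $\sK(\cdot,y)$ and $\sK^*(\cdot,y)$, respectively. The kernel $G(\cdot,x+z_n)$ tends to $\sK^*(\cdot,x)$ after translation by $z_{n+1}$, and to $\sK(\cdot,x)$ after translation by $z_{n-1}$. The currents converge by interior estimates and \eqref{eq:kernel}. Hence all three limits lie in $\mcc$. This gives the expansion of $\sK$ in any basis of $\mcc$.

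By unique continuation, $\int u\bar\phi\phi'$ is an inner product on $\mcc$. Choose an orthonormal basis which diagonalizes $J$. In this basis the identity $Q=1$ reads $i(K-K^*)\big(J(e_\alpha,e_\beta)\big)_{\alpha,\beta}=1$, which proves the remaining claims.
\end{proof}

\subsection{The effective determinant}

Put $\Omega=K-K^*$ and $\Lambda=i\Omega=\diag(\lambda_\alpha)$. For $t\in\mcx$ let $X_t$ be the Hermitian matrix with entries $\int t\,\overline{e_\alpha}e_\beta$. In particular $X_u=1$. For any $m\times m$ matrix $X$ define
\begin{equation}\label{eq:Phi}
\Phi(X)=e^{-\tr KX}\det\big(1+K\Omega^{-1}(e^{\Omega X}-1)\big).
\end{equation}

\begin{proposition}[\textbf{Effective inequality}]\label{prop:Phi}
$|\Phi(X_t)|\le1$ for every $t\in\mcx$, with no restriction on its size.
\end{proposition}

\begin{proof}
Let $X=X_t$ and take an integer $N\ge C_0|t|$. Apply \eqref{eq:E2} to the potential
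$$\frac1N\sum_{a=1}^Nt(\cdot-z_{n+a}).$$
The right-hand side is $C_0|t|^2/N$. The left-hand side involves an $N\times N$ block operator on $L^2(B(0,r))^N$, whose Hilbert--Schmidt norm is bounded independently of $n$ and $N$. By \eqref{eq:ramsey}, as $n\to\infty$ its $(a,a')$ block tends to $\sK t/N$ for $a<a'$ and to $\sK^*t/N$ for $a>a'$. Replacing the diagonal blocks by $\sK t/N$ changes the operator by $O(N^{-1/2})$ in $\|\cdot\|_2$. It therefore changes $\dett$ by $O(N^{-1/2})$.

The resulting operator has finite rank. Its nonzero eigenvalues are those of the block matrix
$$T_N=\tfrac1N\big((K-\Omega\one_{a>a'})X\big)_{a,a'=1}^N.$$
Thus $|\dett(1+T_N)|\le1+O(N^{-1/2})$.

We compute this determinant. First, $\tr T_N=\tr KX$. The matrix $1-\frac1N(\Omega X\one_{a>a'})$ is block unipotent. Its inverse maps the constant column $(\xi,\dots,\xi)$ to the column with entries $(1+\Omega X/N)^{a-1}\xi$. The remaining part of $T_N$ maps $(\xi_a)$ to the constant column with entry $\frac1NKX\sum_a\xi_a$. Hence
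$$\det(1+T_N)=\det\Big(1+\frac{KX}N\sum_{a=1}^N\Big(1+\frac{\Omega X}N\Big)^{a-1}\Big)=\det\Big(1+K\Omega^{-1}\Big[\Big(1+\frac{\Omega X}N\Big)^N-1\Big]\Big).$$
So $\dett(1+T_N)\to\Phi(X)$ as $N\to\infty$.
\end{proof}

\subsection{Counter-propagating states}

The next lemma says that any coupling between a right-moving and a left-moving state would make $|\Phi|$ exceed $1$.

\begin{lemma}[\textbf{Vanishing of the backscattering matrix}]\label{lem:matrix}
Let $X$ be Hermitian, and suppose that $|\Phi(\sigma X+\zeta)|\le1$ for all real $\sigma,\zeta$. Then $X_{\alpha\beta}=0$ whenever $\lambda_\alpha>0>\lambda_\beta$.
\end{lemma}

\begin{proof}
For small real $s$, the matrix $T(s)=\Omega(sX+i)=\Lambda-is\Lambda X$ has no eigenvalue on the imaginary axis. Let $P_\pm=P_\pm(s)$ be its spectral projections for the right and left half-planes. As $y\to+\infty$, uniformly for small $s$,
$$\big(1+K\Omega^{-1}(e^{yT}-1)\big)\big(e^{-yT}P_++P_-\big)\longrightarrow(K-P_-\Omega)\,\Omega^{-1}(P_+-P_-).$$
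At $s=0$,
$$K-P_-\Omega=\tfrac12(K+K^*)-\tfrac i2|\Lambda|.$$
This matrix has a negative definite imaginary part, so it is invertible. The limit above is therefore invertible for small $s$. It follows that, uniformly for small $s$ and large $y$,
\begin{equation}\label{eq:asym}
\log|\Phi(y(sX+i))|=yF(s)+O(1),\qquad F(s)=\re\tr(P_+T)-\re\tr\big(K(sX+i)\big).
\end{equation}

Fix $\sigma\in\R$. The function $f(\zeta)=\Phi(\sigma X+\zeta)$ is entire of exponential type, and $|f|\le1$ on $\R$. By \eqref{eq:asym} with $s=\sigma/y$, we have $y^{-1}\log|f(iy)|\to F(0)$. The Phragm\'en--Lindel\"of theorem \cite[Theorem 6.2.4]{Boas} then gives $\log|f(iy)|\le yF(0)$ for all $y>0$. This holds for every $\sigma$. Taking $\sigma=sy$ and letting $y\to\infty$ in \eqref{eq:asym}, we find
$$F(s)\le F(0)\qquad\text{for small real }s.$$

On the other hand, second-order perturbation theory for the sum of a group of eigenvalues gives
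$$F(s)=F(0)+sF'(0)+s^2\sum_{\lambda_\alpha>0>\lambda_\beta}\frac{\lambda_\alpha|\lambda_\beta|}{\lambda_\alpha+|\lambda_\beta|}\,|X_{\alpha\beta}|^2+O(s^3).$$
Since $F$ has a local maximum at $0$, every term in the sum vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nostanding}]
Suppose that $J(\psi)=0$. Then $\psi_\infty$ is a nonzero element of $\mcc$ with zero current, so there are indices with $\lambda_\alpha>0>\lambda_\beta$. For $t\in\mcx$ we have $\sigma X_t+\zeta=X_{\sigma t+\zeta u}$. Proposition \ref{prop:Phi} and Lemma \ref{lem:matrix} give
$$\int t\,\overline{e_\alpha}e_\beta=0\qquad\text{for all }t\in\mcx.$$
Hence $\overline{e_\alpha}e_\beta=0$ on $B(0,r)$. One of the two continuous factors then vanishes on an open set. This contradicts unique continuation.
\end{proof}

\section{Rigorous formulation of the converse}\label{sec:main}

We can now state the main theorem. What remains of its proof is to count the edge states when none of them has zero current.

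\begin{theorem}[\textbf{Reduction to $|\nu|$ edge states}]\label{thm:main}
Let $M\ge1$, $0<r\le1/4$, $k\in\N$ and $\varepsilon>0$. There is $\gamma=\gamma(M,r,k,\varepsilon)>0$ with the following property. Let $E$ lie in the bulk gap of $\mch$ with constant $M$, and let $\nu$ be the edge index. Then there is a real potential $v$ with
$$\|v\|_{C^k(\R^2)}\le\varepsilon,\qquad v=0\ \text{ outside }\ \bigcup_{j\in\Z}B(p_j,r),$$
such that, for every real $w$ with $\|w\|_\infty\le\gamma$:
\begin{enumerate}
\item the bounded solutions of $(\mch+v+w)\psi=E\psi$ form a space of dimension exactly $|\nu|$, and every nonzero one satisfies $\nu J(\psi)>0$;
\item if $\nu=0$, then $E\notin\sigma(\mch+v+w)$. In particular,
$$\sigma(\mch+v)\cap[E-\gamma,E+\gamma]=\emptyset.$$
\end{enumerate}
\end{theorem}

\begin{remark}
A constant $w$ shifts the energy, so the first conclusion holds throughout $[E-\gamma,E+\gamma]$. The unit spacing of the discs is a normalization, and rescaling allows any spacing. If $E$ is in the essential spectrum of $\mch$, Weyl's theorem shows that a potential opening a gap cannot tend to zero at infinity. Our proof uses compactness and gives no explicit value of $\gamma$. It does not cover discontinuous $a$, unbounded $b$, or systems with spin.
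\end{remark}

\begin{proposition}[\textbf{Counting edge states}]\label{prop:count}
Let $A\in\fA$ and $\nu=\nu(A)$. Suppose that no operator in the hull of $A$ has a nonzero edge state with zero current. Then $\dim\mcb(A)=|\nu|$, and $\nu J(\psi)>0$ for $0\ne\psi\in\mcb(A)$. If $\nu=0$, then $A$ is invertible.
\end{proposition}

\begin{proof}
For every $A'$ in the hull, $\nu(A')=\nu$. The Hermitian form $J$ has no nonzero null vector in $\mcb(A')$, so it is definite there.

\emph{Step 1: upper bound.} Suppose that $\mcb(A')$ contains a subspace $\mathcal F$ of dimension $m\ge1$ on which $J>0$. We claim that $\nu\ge m$.

Limits of translates of an edge state keep its current. So $J$ is positive definite on $\mcb(A'')$ for every $A''$ in the hull of $A'$. The space $\mathcal G=\{\one_{B_0}\psi:\psi\in\mathcal F\}$ has dimension $m$, by unique continuation. Form $L_\beta$ with $A'$, and suppose that $\nu<m$. The map $(\phi,g)\mapsto L_\beta^*\phi-g$ on $H^2\oplus\mathcal G$ has index $m-\nu>0$. Hence there are $\phi_\beta\in H^2$ and $g_\beta\in\mathcal G$ with
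$$A'\phi_\beta=g_\beta-i\beta(\Pi_+-\Pi_-)\phi_\beta,\qquad\|\phi_\beta\|_*+\|g_\beta\|=1.$$
Use the first expression in \eqref{eq:consL2} for $j\ge1$ and the second for $j\le0$. The source $g_\beta$ does not contribute, and we obtain $J_j(\phi_\beta)\le0$ for all $j$.

As $\beta\to0$ and $|j|\to\infty$, every limit of $\tau_j\phi_\beta$ is an edge state with $J\le0$ of an operator in the hull of $A'$. Such a state is zero. Thus $\|\phi_\beta\|_{L^2(B_j)}\to0$ in this joint limit.

Consequently, along a sequence $\beta\to0$, the pair $(\phi_\beta,g_\beta)$ converges locally to a pair $(\phi,g)\neq(0,0)$. It satisfies $A'\phi=g$, and $\tau_j\phi\to0$ as $|j|\to\infty$. For $\psi\in\mathcal F$, \eqref{eq:cons} gives
$$i\langle\psi,g\rangle=J_j(\psi,\phi)-J_{-j}(\psi,\phi)\to0\qquad(j\to+\infty).$$
Hence $g=0$. Then $\phi$ is a nonzero edge state of $A'$ whose current is zero, a contradiction.

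If instead $J<0$ on $\mathcal F$, the same argument with $L_\beta$ in place of $L_\beta^*$ gives $\nu\le-m$. We conclude that $\dim\mcb(A')\le|\nu|$ throughout the hull, and that all currents have the sign of $\nu$.

\emph{Step 2: lower bound.} Let $\nu>0$, and form $L_\beta$ with $A$. Then $\dim\ker L_\beta\ge\nu$. For $\phi\in\ker L_\beta$, \eqref{eq:consL2} gives
$$J_j(\phi)=2\beta\sum_{l\ge j}\|\Pi_l\phi\|^2\quad(j\ge0),\qquad J_j(\phi)=2\beta\sum_{l<j}\|\Pi_l\phi\|^2\quad(j\le0).$$
So $0\le J_j(\phi)\le J_0(\phi)$ for all $j$. We claim that $J_0(\phi)\ge c\|\phi\|_*^2$ on $\ker L_\beta$ for all small $\beta$. Otherwise take a sequence with $\beta\to0$, $\|\phi\|_*=1$ and $J_0(\phi)\to0$, and translate to a disc where $\|\phi\|_{L^2(B_j)}\ge1/2$. The limit is a nonzero edge state with zero current, which is excluded.

Thus $\ker L_\beta$ contains $\nu$ functions which are $J_0$-orthonormal and uniformly bounded in $\|\cdot\|_*$. As $\beta\to0$ they converge along a subsequence to $\nu$ elements of $\mcb(A)$ which are $J$-orthonormal. For $\nu<0$ we use $L_\beta^*$ in the same way.

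\emph{Step 3: the gap.} Let $\nu=0$. By Step 1, no operator in the hull has a nonzero edge state. It follows that
\begin{equation}\label{eq:ulbound}
\|\phi\|_{\ul}\le C\|A\phi\|_{\ul},\qquad\phi\in H^2.
\end{equation}
Indeed, if $\|\phi_n\|_{\ul}=1$ and $\|A\phi_n\|_{\ul}\to0$, then $\|\phi_n\|_*\ge c$ by \eqref{eq:rep}. Suitable translates would converge to a nonzero bounded solution.

Apply \eqref{eq:ulbound} to $e^{-\alpha\sqrt{1+|x-y|^2}}\phi(x)$. For small $\alpha$ the commutator is absorbed by interior estimates, and
$$\|\chi_y\phi\|^2\le C\int e^{-2\alpha|x-y|}|A\phi(x)|^2\,dx.$$
Integration in $y$ gives $\|\phi\|\le C\|A\phi\|$. Since $A$ is self-adjoint, it is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\varepsilon\le1$. There is $0<\gamma\le1/(2M)$ with the following property: if $A'\in\fE$, $\|w'\|_\infty\le\gamma$ and $A'+w'\in\fA$, then $A'+w'$ has no nonzero edge state with zero current. Otherwise take counterexamples with $\|w'\|_\infty\to0$, normalize the states by $\|\psi\|_*=1$, and translate so that $\|\psi\|_{L^2(B_0)}\ge1/2$. Since $\fE$ is compact and translation invariant, a limit would contradict Theorem \ref{thm:nostanding}. The number $\gamma$ depends only on $M,r,k,\varepsilon$, because $\fA$ and $\fE$ do.

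Let $v$ be given by Proposition \ref{prop:exist}, and let $\|w\|_\infty\le\gamma$. The operator $\mch+v+w-E$ belongs to the family \eqref{eq:family}, so its index is $\nu$. Every element of its hull has the form $A'+w'$ above. Proposition \ref{prop:count} now gives both conclusions.
\end{proof}

\section{Topological interpretations}\label{sec:topological}

We give two consequences of Theorem \ref{thm:main}. The first says that the index is a complete obstruction, and that small potentials achieve as much as large changes of the medium.

\begin{corollary}[\textbf{Converse to the bulk--edge correspondence}]\label{cor:converse}
For $E$ in the bulk gap of $\mch$, the following are equivalent.
\begin{enumerate}
\item The edge index vanishes.
\item Some change of $a,b,V$ within a strip $\{d\le M'\}$, of any size and preserving the form \eqref{eq:form}, removes $E$ from the spectrum.
\item For all $k$ and $\varepsilon$, there is a real potential $v$ on the discs $B_j$ with $\|v\|_{C^k}\le\varepsilon$ and $E\notin\sigma(\mch+v)$.
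\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{thm:main} shows that 1 implies 3, and clearly 3 implies 2. Under 2, interpolate the coefficients linearly. Along this path $E$ stays in the bulk gap with a fixed constant, so the index is constant. It vanishes at the endpoint by Proposition \ref{prop:index}.
\end{proof}

The second consequence describes the typical edge spectrum. Let $\mathcal V$ be the Banach space of real functions with bounded continuous derivatives up to order $k$ which vanish outside $\bigcup_jB_j$.

\begin{corollary}[\textbf{Dichotomy for the edge spectrum}]\label{cor:generic}
Let $I$ be an open interval in the bulk gap of $\mch$, with edge index $\nu$.
\begin{enumerate}
\item If $\nu\ne0$, then $I\subset\sigma(\mch+v)$ for every $v\in\mathcal V$. For $v$ in a dense $G_\delta$ subset of $\mathcal V$, there is a dense open set of energies in $I$ at which $\mch+v$ has exactly $|\nu|$ independent edge states, all travelling in the same direction.
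\item If $\nu=0$, then $\sigma(\mch+v)\cap I$ is nowhere dense for $v$ in a dense $G_\delta$ subset of $\mathcal V$.
\end{enumerate}
The second case holds whenever $b=0$.
\end{corollary}

\begin{proof}
Adding $v\in\mathcal V$ preserves the bulk gap and the index. So the first assertion, which is the known gap-filling statement, follows from Proposition \ref{prop:index}. For rational $E\in I$, let $\mathcal V_E$ be the set of $v$ such that both conclusions of Theorem \ref{thm:main} hold for all sufficiently small $w$. This set is open. It is dense, because the theorem applies to $\mch+v_0$ for every $v_0\in\mathcal V$. Intersect the sets $\mathcal V_E$ and use Baire's theorem.
\end{proof}

\section{A typical example}\label{sec:example}

Let $V$ be a super honeycomb lattice potential, $W$ a folding symmetry breaking potential, and $\eta$ a domain wall function, all in the sense of \cite{CZ}. In particular they are real and bounded, and $\eta(\pm\infty)=\pm1$. For a Lipschitz function $h$ consider
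$$\mch^\delta_{edge}=-\Delta+V(x)+\delta\,\eta\big(\delta(x_2-h(x_1))\big)W(x),\qquad\mch^\delta_\pm=-\Delta+V\pm\delta W.$$
A linear $h$ with rational direction gives the operator of \cite{CZ}, up to a rescaling of $\eta$. Here the direction may also be irrational, and the edge may bend.

Assume that $\mch^\delta_+$ and $\mch^\delta_-$ have a common spectral gap $I$. By the band expansions in \cite[Section 6.1]{CZ}, this holds for small $\delta$ if the double Dirac cone is nondegenerate, $c_\sharp\ne0$, and the Dirac energy is attained only at the $\Gamma$ point. The following corollary needs no smallness of $\delta$.

\begin{corollary}[\textbf{Helical-like edge states are not protected}]
For every $E\in I$ and all $k,\varepsilon$, there is a real potential $v$ on the discs $B_j$ with $\|v\|_{C^k}\le\varepsilon$ such that $\mch^\delta_{edge}+v$ has a spectral gap around $E$. For generic $v\in\mathcal V$, the spectrum of $\mch^\delta_{edge}+v$ in $I$ is nowhere dense.
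\end{corollary}

\begin{proof}
By Remark \ref{rem:bulk}, $I$ lies in the bulk gap. Since $b=0$, the index is zero. Apply Theorem \ref{thm:main} and Corollary \ref{cor:generic}.
\end{proof}

The $O(\delta^2)$ splitting in \cite{CZ} occurs near the Dirac energy, under a second-order nondegeneracy condition. Here a gap can be placed at any energy in $I$, whatever the local topological charges and parities of the two bulks. This does not conflict with the protection proved in \cite{AQ1}, since $v$ is not required to be reflection symmetric.

The same proof applies to valley Hall domain walls and to the sharp, piecewise constant edge in \cite[Section 7]{CZ}, whenever the two bulks have a common gap. It also applies to the dielectric rods of \cite{WH} in the polarization governed by $-\Delta\psi=\omega^2n^2(x)\psi$. There we take $A=-\Delta-\omega^2n^2$, and $v$ is a small change of the refractive index $n$.

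\appendix
\section{The form of the index}\label{app}

We show that $\nu$ is the edge index used in the bulk--edge correspondence \cite{KRS,PS,LT}. Wherever that correspondence has been established, $\nu$ is therefore the difference of the two Chern numbers, up to an orientation sign. None of the preceding proofs uses this appendix.

\begin{proposition}[\textbf{Identification of the index}]
Let $A\in\fA$ and $s_0=1/(2M_1)$. Let $g$ be continuous, with $g(s)=0$ for $s\le-s_0$ and $g(s)=1$ for $s\ge s_0$. Let $\Theta$ be the indicator function of $\{x_1>-1/2\}$. Then
$$\nu(A)=\ind\big(\Theta e^{2\pi ig(A)}\Theta+1-\Theta\big).$$
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the norm closure of the bounded operators of finite propagation. Let $\mathcal I\subset\mathcal Q$ be the closure of those which are also locally compact and supported within a bounded distance of the edge. It is an ideal, and its elements commute with $\Theta$ modulo compact operators. By the Combes--Thomas estimate, $(A-i)^{-1}\in\mathcal Q$ and $\Pi(A-i)^{-1}\in\mathcal I$.

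If $\varphi$ is real, continuous and supported in $[-s_0,s_0]$, then \eqref{eq:obs} gives
$$\varphi(A)^2\le4M_1^2\,\varphi(A)\Pi\varphi(A)\in\mathcal I.$$
Hence $\varphi(A)\in\mathcal I$. Fix such a $\varphi\ge0$ with $\varphi(0)>0$, and let $P_t=(1-t)\Pi+t\varphi(A)$. The operators $A\pm iP_t$ are invertible, by Lemma \ref{lem:abs} for $t<1$ and by the functional calculus for $t=1$. Therefore
$$U_t=(A+iP_t)(A-iP_t)^{-1}=1+2iP_t(A-iP_t)^{-1},\qquad0\le t\le1,$$
is a continuous path of invertible elements of $1+\mathcal I$. The index of its compression to the range of $1-\Theta$ is constant.

At $t=0$ this index is $\nu(A)$, by the triangular form in the proof of Proposition \ref{prop:index}. At $t=1$ we have $U_1=f(A)$ with $f(s)=(s+i\varphi(s))/(s-i\varphi(s))$. This function has winding number $-1$. So it is homotopic to $e^{-2\pi ig}$ among unimodular functions equal to $1$ outside $(-s_0,s_0)$. Taking the adjoint and exchanging the two half-planes each reverse the sign of the index, which gives the formula.
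\end{proof}

\end{document}
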